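# The classification of coplanar constant mean curvature $k$-noids in hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $H>1$ and $k\ge3$ we classify the Alexandrov-embedded surfaces of constant mean curvature $H$ in $\mathbb H^3$ that have genus zero and $k$ ends on a circle at infinity. This includes all genus-zero surfaces with three ends. The moduli space is homeomorphic to $\mathbb R^{2k-3}$, the possible neck sizes are determined exactly, and every surface is nondegenerate. The proof transforms the surfaces into spacelike graphs in a Robertson–Walker spacetime. It also applies to surfaces with infinitely many ends, in $\mathbb H^3$ and in $\mathbb R^3$.

## 1. Introduction

Fix $H>1$ and put $a=H+\sqrt{H^2-1}$. A *$k$-noid* is an Alexandrov-embedded immersion $f:M\to\mathbb H^3$ of mean curvature $H$, where $M$ is a closed connected surface with $k$ punctures. *Alexandrov-embedded* means that the ends are embedded, that $f$ extends to a proper immersion of a 3-manifold $W$ with $\partial W=M$, and that the mean curvature vector points into $W$.

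By Korevaar, Kusner, Meeks and Solomon [KKMS], each end converges exponentially to a Delaunay unduloid. It therefore has a limit point at infinity and a neck radius $R\in(0,\operatorname{arcoth}a]$. The $k$-noid is *coplanar* if its limit points lie on a circle. This is automatic for $k=3$.

### Previous results

In [KKMS] it is shown that embedded examples with one end do not exist, those with two ends are unduloids, and those with three ends have a mirror plane. Loop group methods give immersed trinoids [SKKR] and symmetric immersed surfaces with more ends [RS], without deciding Alexandrov-embeddedness. Raujouan [Ra] constructed Alexandrov-embedded $k$-noids with sufficiently small necks. To my knowledge, no classification was known in $\mathbb H^3$ for any $H>1$ and $k\geq 3$.

In $\mathbb R^3$, Große-Brauckmann, Kusner and Sullivan classified the coplanar genus-zero $k$-noids by spherical metrics [GKS1, GKS2]. With Korevaar and Ratzkin they proved nondegeneracy [GKKRS]. Their proofs use that the conjugate minimal surface in $\mathbb S^3$ is bounded by fibres of a single Hopf fibration. This fails for surfaces in $\mathbb H^3$.

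### New results

A *spherical surface* $D$ is a connected Riemannian surface of curvature $1$. The points added in its metric completion form the set $\partial D$ of *vertices*. A *$k$-point metric* is a spherical open disc with exactly $k$ vertices. Let $\mathcal D_k$ be the space of these up to isometry, with cyclically labelled vertices [GKS2]. The developing map sends the vertices to points $v_1,\dots,v_k\in\mathbb S^2$.

Let $\mathcal M_k(H)$ be the space of congruence classes of coplanar genus-zero $k$-noids. Each has a mirror plane $P$ (Lemma 9), and we label the ends in their cyclic order along the mirror curves. The topology is smooth convergence on compact sets of labelled, mirror-symmetric parametrisations.

Write $h$ for the signed distance to $P$, $g_M$ for the induced metric and $\nu$ for the unit normal opposite to the mean curvature vector. Put $c=\langle\nu,\partial_h\rangle$. On the upper half $M^+=\{h>0\}$ define
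$$g_D=(ac-\tanh h)^2g_M+(a^2-\tanh^2h)\,dh^2,\qquad \Phi(M)=(M^+,g_D).\tag{1}$$

**Theorem A.** *For all $H>1$ and $k\ge3$, the map $\Phi:\mathcal M_k(H)\to\mathcal D_k$ is a homeomorphism. In particular $\mathcal M_k(H)\cong\mathbb R^{2k-3}$. If the $j$-th end has neck radius $R_j$, then*
$$\operatorname{dist}(v_{j-1},v_j)=\ell_j:=\pi(1+a\sinh R_j-\cosh R_j)\in(0,\pi].$$

**Corollary B.** *Neck radii $R_1,\dots,R_k\in(0,\operatorname{arcoth}a]$ occur in $\mathcal M_k(H)$ if and only if the $\ell_j$ are the side lengths of a closed spherical polygon with at least three distinct vertices. In particular, a genus-zero trinoid with these radii exists if and only if*
$$\ell_1+\ell_2+\ell_3\le2\pi,\qquad \ell_i\le\ell_j+\ell_m\quad(\{i,j,m\}=\{1,2,3\}).$$
*There are exactly two such labelled trinoids if all the inequalities are strict, and exactly one otherwise.*

Let $s$ denote distance along the asymptotic axes. Moving a limit point produces a Jacobi field of size $e^s$, so the analogue of Euclidean nondegeneracy is the following.

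**Theorem C.** *Let $M\in\mathcal M_k(H)$ and let $\delta>0$ be small. No nonzero Jacobi field on $M$ is $O(e^{-(1+\delta)s})$. The Jacobi fields that are $O(e^{(1+\delta)s})$ form a space of dimension $3k$. No symmetry is imposed on these fields.*

Theorem A is deduced from a statement without finiteness assumptions. A *bigraph* is a complete connected immersed surface of mean curvature $H$ such that:

- its second fundamental form and its height $h$ are bounded;
- the reflection in $P$ lifts to an involution of $M$ with fixed set $f^{-1}(P)$, whose components we call *mirror curves*;
- $c\ge0$ on $M^+$.

The same definition applies in $\mathbb R^3$ with $H>0$. There we replace (1) by $g_D=4H^2(c^2g_M+dh^2)$.

**Theorem D.** *In $\mathbb H^3$ and in $\mathbb R^3$ the following hold.*

1. *If $M$ is a bigraph, then $\Phi(M)$ is a spherical surface. Its vertex set is nonempty, uniformly discrete, and in bijection with the mirror curves.*
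2. *A bigraph of any topology is determined by $\Phi(M)$. Every isometry $\Phi(M_1)\to\Phi(M_2)$ is induced by a congruence.*
3. *Every simply connected spherical surface with nonempty, uniformly discrete vertex set is $\Phi(M)$ for some bigraph $M$.*

We do not treat non-coplanar surfaces, or existence in positive genus.

The main idea is that $h$, as a function on $(M^+,g_D)$, solves a scalar Lorentzian mean curvature equation with a comparison principle. In $\mathbb R^3$ this transformation amounts to Lawson's correspondence followed by the Calabi-type duality of Lee [Le]. That duality needs a Killing submersion (see [DLM]). Ours does not.

## 2. The duality

### Normalisation

Multiply all lengths by $a$. The ambient curvature becomes $-\epsilon$ with $\epsilon=a^{-2}$, and the mean curvature, still denoted by $H$, becomes
$$H=\tfrac12(1+\epsilon).$$
Euclidean space is the case $\epsilon=0$. Thus $0\le\epsilon<1$. Put $\kappa=H-\epsilon=\frac12(1-\epsilon)>0$. The letter $K$ denotes positive constants.

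The ambient metric is $dh^2+C^2g_P$. With primes denoting $d/dh$, we use
$$C=\cosh(\sqrt\epsilon\,h),\qquad z=\int_0^hC,\qquad t=\frac{C'}C=\frac{\epsilon z}C,\qquad t'=\epsilon-t^2 .$$
The ambient Hessian of $z$ is $\epsilon z$ times the metric. On a surface of mean curvature $H$, put $A=\nabla\nu$ and $n=Cc$. Using the Codazzi equation,
$$\nabla n=A\nabla z,\qquad \Delta z=2\epsilon z-2Hn,\qquad \Delta n=2\epsilon Hz-|A|^2n.\tag{2}$$
Hence, with the Jacobi operator $L=\Delta+|A|^2-2\epsilon$,
$$\Delta(n-Hz)=-(|A|^2-2H^2)\,n,\qquad Ln=-2\epsilon\,(n-Hz).\tag{3}$$
So $n-Hz$ is superharmonic where $n\ge0$, as in Serrin's height estimate.

### The spacetime

Define
$$F=(1-t^2)^{-1/2},\qquad y=\frac{\epsilon-t^2}{1-t^2},\qquad\mathcal H=1-\epsilon+2y,\qquad\tau=\int_0^h\frac{dh}F .$$
Then $1\le F\le(1-\epsilon)^{-1/2}$, $F'/F=ty$ and $0\le y\le\epsilon$. Also $y'\le0$ for $h\ge0$.

For a spherical surface $D$, give $D\times\mathbb R$ the Lorentzian metric
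$$-dh^2+F^2g_D=F^2(-d\tau^2+g_D).$$
The graph $S$ of a function $h$ is spacelike when $|\nabla\tau|<1$ in the metric $g_D$. Let $N$ be its future unit normal and put $\gamma=(1-|\nabla\tau|^2)^{-1/2}$. Our equation is
$$\operatorname{div}_SN=-\mathcal H(h),\qquad\text{that is,}\qquad \mathcal Q\tau:=\operatorname{div}_D(\gamma\nabla\tau)=-2F'\gamma-F\mathcal H.\tag{E}$$
Solutions are always assumed smooth and spacelike. For solutions with $h\ge0$,
$$-K_0\gamma\le\mathcal Q\tau\le-2\kappa,\qquad K_0=K_0(\epsilon).\tag{4}$$

**Lemma 1.** *Where $h\ge0$, every future unit timelike vector $V$ satisfies*
$$\tfrac12\mathcal H^2+\operatorname{Ric}(V,V)-V(\mathcal H)>0.$$

*Proof.* The warped product formula is
$$\operatorname{Ric}(V,V)=-2F''/F+\big(dh(V)^2-1\big)\big(F^{-2}-(F'/F)'\big).$$
Here $F''/F=y^2+ty'\le y^2$ and $F^{-2}-(F'/F)'=(1-t^2)(1-y^2)-ty'\ge0$. So $\operatorname{Ric}(V,V)\ge-2y^2$. Finally, $\mathcal H>2y$ and $V(\mathcal H)\le0$. ∎

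Let $B$ be the second fundamental form of $S$. The linearisation of (E) under a normal variation $\rho N$ is
$$\Delta_S\rho-\big(|B|^2+\operatorname{Ric}(N,N)-N(\mathcal H)\big)\rho=0.\tag{5}$$
Since $|B|^2\ge\frac12\mathcal H^2$, the coefficient in brackets is positive.

### The correspondence

Put $\lambda_1=1-tc$ and $\lambda_2=c-t$. In our normalisation, (1) reads
$$g_D=\lambda_2^2\,g_M+d\tau^2.\tag{6}$$
The eigenvalues of $g_D$ relative to $g_M$ are $\lambda_1^2$, in the direction of $\nabla h$, and $\lambda_2^2$. If $h\ge0$ and $c>t$, then $0<\lambda_2\le\lambda_1\le1$. Hence
$$g_D\le g_M,\qquad\gamma=\lambda_1/\lambda_2.\tag{7}$$

**Proposition 2.** *If an immersion of mean curvature $H$ has $h\ge0$ and $c>t$, then $g_D$ is spherical and $h$ solves (E). The pair $(g_D,h)$ determines the immersion up to isometries of $P$. Conversely, every solution $h\ge0$ of (E) on a simply connected spherical surface arises in this way.*

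*Proof.* On a Riemann surface with local coordinate $w$, consider a function $h\ge0$, complex 1-forms
$$\eta=p\,dw+q\,d\bar w,\qquad\beta=i*\eta-t\eta=(1-t)p\,dw-(1+t)q\,d\bar w,$$
and real 1-forms $\omega$ and $\hat\omega=\omega+*dh$. Assume
$$p\bar q=-h_w^2,\qquad(1-t)|p|>(1+t)|q|.\tag{8}$$
The equation says that $g_M:=|\eta|^2+dh^2$ is conformal, or equivalently that $|\beta|^2-d\tau^2$ is conformal. Then $g_M=(|p|+|q|)^2|dw|^2$, and $g_D:=|\beta|^2$ satisfies (6) with $c=(|p|-|q|)/(|p|+|q|)$.

Consider the systems
$$d\eta+i\omega\wedge\eta=t\,dh\wedge\eta,\qquad d\omega=t'\,\tfrac i2\eta\wedge\bar\eta,\tag{I}$$
$$d\beta+i\hat\omega\wedge\beta=0,\qquad d\hat\omega=-\tfrac i2\beta\wedge\bar\beta.\tag{II}$$
System (I) says that $\eta/C$ is a unit coframe, with connection form $\omega$, for a metric of curvature $-\epsilon$. Its developing map to $P$, together with $h$, is a conformal immersion. System (II) says that $\beta$ is a unit coframe for a spherical metric.

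Thus an immersion with $c>t$ gives data satisfying (8) and (I). A spacelike graph over a spherical surface gives data satisfying (8) and (II).

In the first case, the mean curvature equals $H$ exactly when
$$\Delta_Mh=t(1+c^2)-2Hc.$$
In the second case, $g_S=F^2\lambda_2^2g_M$ and $\Delta_Sh=-ty(1+\gamma^2)+\gamma\operatorname{div}_SN$. So (E) holds exactly when
$$\Delta_Mh=-F^2\big[ty(\lambda_1^2+\lambda_2^2)+\mathcal H\lambda_1\lambda_2\big].$$
The two right-hand sides agree, because
$$\mathcal H-(1+t^2)y=1-t^2,\qquad(1+t^2)\mathcal H-4t^2y=2H(1-t^2).$$
Both conditions therefore read
$$2h_{w\bar w}=(H+t)|q|^2-(H-t)|p|^2.\tag{9}$$

It remains to show that (I) and (II) are equivalent given (8) and (9). Their second equations differ by (9), since $(1\pm t)^2+t'=2(H\pm t)$.

For the first equations, put $\nabla=d+i\omega$ and define $e_1,e_2$ by
$$\nabla_{\bar w}p=Hh_{\bar w}p-(H+t)h_wq+e_1,\qquad\nabla_wq=(H-t)h_{\bar w}p-Hh_wq+e_2 .$$
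The first equation of (I) is $e_1=e_2$. The first equation of (II) is
$$(1+t)\nabla_wq+(1-t)\nabla_{\bar w}p+(1+t+t')h_wq-(1-t+t')h_{\bar w}p=0,$$
which reduces to $(1-t)e_1+(1+t)e_2=0$.

Differentiating $p\bar q=-h_w^2$ with respect to $\bar w$ and using (9) gives $\bar qe_1+p\bar e_2=0$. By the inequality in (8), this relation and either first equation force $e_1=e_2=0$. Then the other first equation holds too.

Finally, $(g_D,h)$ determines the metric $|\eta/C|^2$. This determines the projection to $P$ up to an isometry. ∎

By (7), a solution $h\geq 0$ of (E) determines $c>t$ and $n$, and by Proposition 2 these satisfy (2) and (3). Suppose that $n\ge Hz$. Then $Hz\le C$, which bounds $h$ because $H>\sqrt\epsilon$. Moreover
$$\frac1\gamma\ \ge\ \lambda_2=\frac{n-\epsilon z}C\ \ge\ \frac nK\ \ge\ c_0\tau,\tag{10}$$
with $K$ and $c_0>0$ depending only on $\epsilon$.

## 3. Solving the dual equation

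Let $D$ be a spherical surface with $\partial D\ne\emptyset$, and let $r=\operatorname{dist}(\cdot,\partial D)$. For each $x$, the exponential map gives a local isometry into $D$ from the open spherical cap of radius $r(x)\le\pi$. Call a solution of (E) on $D$ *admissible* if
$$0<\tau\le r,\qquad n\ge Hz.$$

We often use the touching principle: at an interior maximum of $\tau_1-\tau_2$, spacelike functions satisfy $\mathcal Q\tau_1\le\mathcal Q\tau_2$.

For $b\ge0$, define a radial function $\psi_b(\varrho)$ on $\mathbb S^2$ by
$$\psi_b(0)=0,\qquad\frac{\partial_\varrho\psi_b}{\sqrt{1-(\partial_\varrho\psi_b)^2}}=\kappa\,\frac{\cos\varrho-\cos b}{\sin\varrho}.$$
Then $\mathcal Q\psi_b=-\kappa$. The function $\psi_0$ is smooth at the centre and negative elsewhere. For small $b>0$, we have $\psi_b=\varrho-O(\varrho^3)$.

**Lemma 3.** *On a fixed open spherical cap, the solutions with $h>0$ and $n\ge Hz$ form a compact family in $C^\infty_{\rm loc}$.*

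*Proof.* On a closed ball of radius $\delta$ in the cap, (4) and the touching principle give $\tau\ge\psi_0-\psi_0(\delta)$. So $\tau\ge|\psi_0(\delta)|$ at its centre. Now (10) makes (E) locally uniformly elliptic, and interior estimates [GT] apply. ∎

**Proposition 4.** *There is at most one admissible solution on $D$.*

*Proof.* We maximise Lorentzian distance, as in the argument of Brill and Flaherty [BF]. Let $S_1,S_2$ be the graphs of admissible solutions, and suppose that $h_2>h_1$ somewhere. Let $T$ be the supremum of the lengths of future timelike curves from $S_1$ to $S_2$. Then $0<T<\infty$.

We first arrange that $T$ is attained. Take curves with lengths tending to $T$, ending over points $x_i$. Let $\Lambda_i$ be the lengths of their projections to $D$, and $\theta_i$ their increments of $\tau$. Then $\theta_i<\tau_2(x_i)\le r(x_i)$. The Lorentzian lengths are at most $(\sup F)(\theta_i^2-\Lambda_i^2)^{1/2}$. Hence $\Lambda_i\le r(x_i)-\delta$ for a fixed $\delta>0$.

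Lift the curves and both solutions to the cap of radius $r(x_i)$, and pass to a limit by Lemma 3. We get two solutions over a cap. No timelike curve over the cap from the first graph to the second is longer than $T$, since it could be perturbed to such a curve for large $i$.

The limiting endpoints have Lorentzian distance at least $T$ in the globally hyperbolic spacetime $\mathbb S^2\times\mathbb R$. A maximising geodesic between them projects to a shortest arc ending at the centre, so it stays over the cap. Thus a unit-speed geodesic $\sigma:[0,T]\to\{h>0\}$ maximises length between the limit graphs. It meets both orthogonally.

Apply the second variation formula to $\varphi E_1$ and $\varphi E_2$, where the $E_i$ are parallel, orthonormal and normal to $\sigma$. Summing and using (E),
$$0\ge-\big[\varphi^2\mathcal H\big]_0^T+\int_0^T\big(\varphi^2\operatorname{Ric}(\dot\sigma,\dot\sigma)-2\dot\varphi^2\big).$$
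Choose $\varphi>0$ with $\dot\varphi=-\frac12\mathcal H\varphi$. The right-hand side becomes
$$\int_0^T\varphi^2\big(\tfrac12\mathcal H^2+\operatorname{Ric}(\dot\sigma,\dot\sigma)-\dot\sigma(\mathcal H)\big),$$
which is positive by Lemma 1. This is a contradiction. ∎

**Proposition 5.** *If $D$ is simply connected, it carries an admissible solution.*

*Proof.* Let $\Omega\subset D$ be a smooth closed disc. We seek a solution on $\Omega$ that is positive inside and zero on $\partial\Omega$.

*A priori estimates.* For such a solution, $n=1/\gamma$ on $\partial\Omega$. So (3) gives
$$n-Hz\ge\min_{\partial\Omega}1/\gamma>0.\tag{11}$$
Hence $h$ is bounded and (10) holds.

Let $d$ be the distance to $\partial\Omega$, smooth on a thin collar $\{d\le d_0\}$. By (10), $|\nabla\tau|^2\le1-c_0^2\tau^2$. Therefore $\tau\le c_0^{-1}\sin(c_0d_0)<d_0$ on $\{d=d_0\}$.

Fix $\Lambda>\sup|\Delta d|+2K_0$ and define $\chi(d)$ by
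$$\chi(0)=0,\qquad\frac{\partial_d\chi}{\sqrt{1-(\partial_d\chi)^2}}=\mu e^{-\Lambda d}.$$
As $\mu\to\infty$ we have $\chi\to d$ uniformly. Fix $\mu$ so large that $\chi(d_0)>c_0^{-1}\sin(c_0d_0)$ and $\gamma_\chi\le2\mu e^{-\Lambda d}$. Then
$$\mathcal Q\chi=\mu e^{-\Lambda d}(\Delta d-\Lambda)<-K_0\gamma_\chi .$$
At a positive maximum of $\tau-\chi$ the gradients would agree, contradicting (4). So $\tau\le\chi$ in the collar.

This bounds $\gamma$ on $\partial\Omega$, and then on $\Omega$ by (10) and (11). The equation is thus uniformly elliptic, and [GT, Chapters 13 and 6] bound all derivatives.

*Continuity method.* Deform $\Omega$ through smooth closed discs in $D$ to a small geodesic disc. On that disc a solution is given by Proposition 2, applied to a small cap of a round $H$-sphere with boundary in $P$.

Solvability is a closed condition by the estimates. It is open because (5) is invertible with Dirichlet conditions. Positivity is preserved by (4), the strong maximum principle and Hopf's lemma. So there is a solution on $\Omega$.

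Finally, exhaust $D\cong\mathbb R^2$ by such discs. The solutions satisfy $\tau\le\operatorname{dist}(\cdot,\partial\Omega)\le r$, and Lemma 3 gives an admissible limit. ∎

## 4. Proof of Theorem D

**Proposition 6.** *A bigraph satisfies statement 1 of Theorem D, and its height is an admissible solution on $\Phi(M)$.*

*Proof.* By symmetry, $M$ meets $P$ orthogonally and $M^+$ is connected.

*Step 1: $n\ge Hz$ on $M^+$.* Suppose that $m=\inf_{M^+}(n-Hz)<0$. Move a minimising sequence into a compact set by isometries of $P$. Bounded curvature gives a complete connected limit surface on which the infimum is attained, at a point with $h>0$.

By (3), $n-Hz\equiv m$ on the component of $\{h>0\}$ containing that point. There $z\ge|m|/H$, so this component is the whole limit surface. We cannot have $n\equiv0$, since $z$ would then be constant and $n=C$. So (3) shows that the limit is umbilic on an open set, and hence is a round sphere. But $n<0$ at its lowest point, a contradiction.

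Thus $c-t\ge\kappa z/C>0$ on $M^+$, and Proposition 2 applies.

*Step 2: points of small height are uniformly close to $\partial M^+$.* Otherwise a limit of local graphs is a disc of mean curvature $H$ with $z\ge0$ and $n\ge0$, and with $z=0$ at its centre. There $n=1$, so $\Delta z=-2H<0$ by (2). This is impossible at a minimum.

Since $n=0$ on $\partial M^+$ and $\nabla n$ is bounded, there is $h_0>0$ with $|\nabla h|\ge\frac12$ on $\{0\le h\le h_0\}$. This set is a disjoint union of collars, one for each mirror curve.

*Step 3: the vertices.* By (6), $g_D$ extends continuously to $\partial M^+$ and gives the mirror curves length zero. Each mirror curve therefore defines one vertex. Since $|d\tau|<1$, different curves give vertices at distance at least $2\tau(h_0)$.

There are no other vertices. Indeed, where $h$ is bounded below, $g_D$ is comparable to the complete metric $g_M$ by (10). So a divergent Cauchy sequence has $h\to0$. It eventually stays in one collar and converges to that collar's vertex.

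Finally, $\tau$ vanishes at the vertices, so $\tau\le r$. ∎

Statement 2 of Theorem D now follows from Propositions 2 and 4. For statement 3, we must show that each vertex opens up into a smooth mirror curve.

**Proposition 7.** *Let $D$ be simply connected with $\partial D\neq\emptyset$. Suppose that distinct vertices have distance at least $4\delta$, where $0<\delta<1$. Then $D=\Phi(M)$ for a bigraph with $|A|\le K(\epsilon,\delta)$.*

*Proof.* Let $h$ be the admissible solution, and let $f$ be the immersion of $D$ given by Proposition 2.

*Step 1: $\tau\ge r-Kr^3$ where $r\le\delta$.* Let $\phi:D\to\mathbb S^2$ be the developing map and let $v$ be a vertex. If $\operatorname{dist}(x,v)<2\delta$, then $r(x)=\operatorname{dist}(x,v)$. A geodesic of this length joins $x$ to $v$, since otherwise $\exp_x$ would be defined on a larger ball. Hence $r(x)=\operatorname{dist}(\phi(x),\phi(v))$.

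It follows that paths in the punctured cap of radius $2\delta$ about $\phi(v)$ lift. So the punctured neighbourhood of $v$ covers that punctured cap. Work on its universal cover, with polar coordinates $(r,\vartheta)$, $\vartheta\in\mathbb R$.

Choose $b>0$ so small that $\psi_b(\delta)<0$. Suppose that $m=\sup_{r\le\delta}(\psi_b(r)-\tau)>0$. For small $\mu>0$, the function
$$\psi_b(r)-\mu\sqrt{1+\vartheta^2}-\tau$$
has a maximum of at least $m/2$, attained where $m/2\le r<\delta$. The touching principle gives $-\kappa+O(\mu)\le-2\kappa$, which is false for small $\mu$. Thus $\tau\ge\psi_b(r)\ge r-Kr^3$.

*Step 2: estimates at scale $h$.* Since $g_D\le g_M$ and $\tau\le r$, a path of finite $g_M$-length can leave $D$ only if $h\to0$ along it. So the $g_M$-distance from $x$ to the boundary is at least $h(x)$.

By (3), $n>0$ and $Ln\le0$, so the immersion is stable. Stable two-sided surfaces of constant mean curvature satisfy $|A|\le K/\min\{1,\operatorname{dist}(\cdot,\partial)\}$ by [RST]. Hence $|A|\le K/h$.

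By (2) and $Hz\le n$, we get $|\Delta n|\le Kn/h^2$. Harnack's inequality and the gradient estimate, applied in local graphs, give
$$n\ge n(x)/K\ \text{ on }B_M\big(x,\tfrac12h(x)\big),\qquad|\nabla n|\le Kn/h.\tag{12}$$

*Step 3: bounded curvature.* Let $r(x)\le\delta$, and let $\sigma$ be the unit-speed $g_D$-geodesic from $x$ to the nearest vertex. By (6) and (7),
$$1-|d\tau(\dot\sigma)|\ge\tfrac12\big(1-d\tau(\dot\sigma)^2\big)=\tfrac12\lambda_2^2|\dot\sigma|_M^2\ge\tfrac12\lambda_2^2|\dot\sigma|_M .$$
Integrate along $\sigma$, and use (10) and (12) on the initial part of $g_M$-length $h(x)/2$. With Step 1 this gives
$$Kr(x)^3\ge r(x)-\tau(x)\ge n(x)^2h(x)/K .$$
For small $r$, Step 1 gives $r\le2h$, and so $n\le Kh$. Elsewhere $h$ is bounded below, by the proof of Lemma 3. Hence $n\le Kh$ everywhere.

By (2) and (12), $|A\nabla z|\le K$. For small $h$ we have $|\nabla z|^2=C^2-n^2\ge\frac12$. Since $\operatorname{tr}A=2H$, this bounds all of $A$ there. Step 2 bounds it elsewhere.

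*Step 4: reflection.* Let $h(x)$ be very small. Take Fermi coordinates $(u_1,u_2,h)$ over $P$, centred below $f(x)$, with $\partial_{u_1}$ tangent to the surface at $x$. The tangent plane is almost vertical, because $n\le Kh$.

By the curvature bound and the first sentence of Step 2, the surface continues from $x$ as a graph $u_2=G(u_1,h)$ over $\{|u_1|<\varrho,\ 0<h<\varrho\}$. The size $\varrho$ and the $C^2$ norm of $G$ are uniformly controlled.

So $G$ is $C^{1,1}$ up to $h=0$, where $G_h=0$. Its even extension is $C^{1,1}$ and solves the mean curvature equation almost everywhere. It is therefore smooth.

These charts make the completion of $(D,g_M)$ a smooth surface with boundary. Its double is the required bigraph. ∎

This proves Theorem D. We also need continuous dependence.

**Lemma 8.** *Let $D_i=\Phi(M_i)$ and $D=\Phi(M)$ be as in Proposition 7, with a common $\delta$. Suppose that there are embeddings $\jmath_i$ of an exhaustion of $D$ into $D_i$, such that $\jmath_i^*g_{D_i}\to g_D$ locally smoothly and $\limsup r_i\circ\jmath_i\le r$. Then, after isometries of $P$, $M_i\to M$ smoothly on compact subsets of $M$.*

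*Proof.* By Lemma 3 and Proposition 4, $h_i\circ\jmath_i\to h$. By Proposition 2 we can arrange that $f_i\circ\jmath_i\to f$ locally smoothly on $M^+$.

By Proposition 7, around every point the $M_i$ are graphs of uniform size with uniform bounds on all derivatives. The graphs centred at a fixed small positive height cover a neighbourhood of the mirror curves. By unique continuation they converge to the corresponding graphs in $M$. Reflection completes the proof. ∎

## 5. Proof of Theorem A and Corollary B

From now on $\epsilon>0$.

### Known facts about $k$-point metrics

For $\ell\in(0,\pi]$, let $D_\ell$ be the universal cover of $\mathbb S^2$ minus two points at distance $\ell$. It is a bi-infinite chain of spheres, each slit along a shortest arc between the two points. A *ray* is half of this chain.

Let $\mathcal T_k$ be the space, modulo $SO(3)$, of $k$-tuples in $\mathbb S^2$ that contain at least three distinct points and whose cyclically consecutive entries differ.

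* **(F1)** A $k$-point metric is the union of a polygon with compact completion and $k$ disjoint rays. The $j$-th ray has slit length $\operatorname{dist}(v_{j-1},v_j)$. The $2$-point metrics are the $D_\ell$. See [GKS2, §2.1].
* **(F2)** For $k\ge3$, give $\mathcal D_k$ the topology of convergence of developing maps. Then it is a $(2k-3)$-manifold, and the vertex map $\mathcal D_k\to\mathcal T_k$ is a surjective local homeomorphism. For $k=3$ it is bijective. See [GKS1], [GKS2, §3] and the summary in [GKKRS, §2].
* **(F3)** $\mathcal D_k\cong\mathbb R^{2k-3}$.

Fact (F3) was announced by Kusner and his collaborators, and follows from Nevanlinna's theorem [Ne]. By that theorem, the developing maps of the surfaces in (F1) are exactly the meromorphic functions on $\mathbb C$ whose Schwarzian is a polynomial of degree $k-2$. The labelling fixes a unique affine coordinate in which the polynomial is monic and centred. This gives a continuous bijection $\mathbb C^{k-3}\times PSL_2(\mathbb C)/SO(3)\to\mathcal D_k$, which is a homeomorphism by invariance of domain.

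### Coplanar $k$-noids are bigraphs

**Lemma 9.** *Let $M$ be a $k$-noid of any genus, $k\geq 2$, with limit points in $\partial_\infty P$. Then $M$ is a bigraph over $P$.*

*Proof.* This is Alexandrov reflection for immersed solids [Al], in the hyperbolic form of [LR]. The asymptotics show that $|A|$ and $h$ are bounded on $M$.

A shortest geodesic from a point of $W$ to $M$ has no interior focal point. It is therefore no longer than the radius of the round $H$-sphere. Hence $h$ is bounded on $W$.

Let $Z$ generate translation along a geodesic perpendicular to $P$, and let $P_\sigma$ be the translates of $P$. For $\sigma>0$ the plane $P_\sigma$ is ultraparallel to $P$. By properness, the part of $W$ beyond it is compact, and it is empty for large $\sigma$.

Reflect this part in $P_\sigma$, lifting the reflection along the flow lines of $Z$ in $W$, and decrease $\sigma$. A first interior or boundary contact at some $\sigma>0$ would, by the maximum principle, make $M$ the double of a compact piece. So the process continues to $\sigma=0$. The same holds from the other side.

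Thus the reflection in $P$ lifts to an involution of $W$ whose fixed set is the preimage of $P$. Moreover $\langle\nu,Z\rangle\ge0$ on $M^+$. Choosing the axis of $Z$ through a given point gives $c\ge0$ there. ∎

For $k\ge3$ the plane $P$ is unique. Otherwise there would be at most two limit points. Then $M$ would be symmetric in all planes through a geodesic, hence rotational, which forces $k\le2$.

Suppose that $M$ has genus zero. The involution extends to a reflection of the compactified sphere. Every end meets $P$ arbitrarily far out, so all punctures lie on the fixed circle. Thus $M^+$ is a disc with $k$ mirror curves $\Gamma_j$, where $\Gamma_j$ joins end $j$ to end $j+1$.

By Theorem D, $\Phi:\mathcal M_k(H)\to\mathcal D_k$ is well defined and injective.

### Unduloids

In this paragraph we return to curvature $-1$. Let $U$ be an unduloid with axis in $P$ and neck radius $R$. Then $\Phi(U)$ is a $2$-point metric. The upper half of a neck is fixed by a reflection, so it is a $g_D$-geodesic joining the two vertices. Its length is
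$$\int(a-c\tanh h)\,ds=\pi a\sinh R-\pi(\cosh R-1).$$
Here we applied the divergence theorem on the half-disc spanned by the neck, where $\tanh h\,\partial_h$ has divergence $1$.

This length increases from $0$ to $\pi$ as $R$ runs through $(0,\operatorname{arcoth}a]$. Hence for every $\ell\in(0,\pi]$ we have $D_\ell=\Phi(U_\ell)$, where $U_\ell$ is the unduloid with $\ell=\pi(1+a\sinh R-\cosh R)$.

Let $\sigma$ be the isometry of $D_\ell$ that shifts the chain by one sphere. By Theorem D it is induced by an orientation-preserving isometry of $P$ that preserves $U_\ell$ and has infinite order. This is a nontrivial translation along the axis, which we call one *period*.

### Surjectivity

Let $D\in\mathcal D_k$, and let $M$ be the bigraph with $\Phi(M)=D$. The surface $\overline{M^+}$ is simply connected and has $k$ boundary components, so it is a closed disc minus $k$ boundary points. Hence $M$ is a sphere with $k$ punctures.

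Consider a ray $E\subset D$ of slit length $\ell$. Identify it with half of $D_\ell$ so that $\sigma E\subset E$. Apply Lemma 8 to the isometric embeddings $\sigma^m:\sigma^{-m}E\to D$. For large $m$, we find in $M$ a $C^1$-small normal graph over any prescribed number of periods of a copy of $U_\ell$. Passing from $m$ to $m+1$ shifts this piece by one period, up to an error tending to zero.

Let $P_m$ be the plane perpendicular to the axis at the centre of the $m$-th copy. For large $m$, it cuts the graph in a single closed curve. The planes $P_{m-1},P_m,P_{m+1}$ are a definite distance apart, and $P_m$ separates the other two. This holds because it holds for an exact unduloid and is an open condition in hyperbolic space.

The annulus between the $m$-th and $(m+1)$-st curves is embedded and lies in the slab between $P_m$ and $P_{m+1}$. These slabs have disjoint interiors and leave every compact set. So the annuli form a properly embedded end of $M$, whose asymptotic unduloid is congruent to $U_\ell$.

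The $k$ disjoint rays give all $k$ ends. Thus $f$ is proper, the ends are embedded, and the formula for $\ell_j$ holds.

Finally, put
$$W=\{(x,\zeta):x\in\overline{M^+},\ |\zeta|\le h(x)\}.$$
Send $(x,\zeta)$ to the point at height $\zeta$ over the projection of $f(x)$ to $P$. Over $M^+$ this is an immersion, because $c>0$. Near a mirror curve, the even function $G$ of Proposition 7 is strictly monotone for $h>0$, so $W$ is locally one side of its graph.

Thus $W$ is a closed ball minus $k$ boundary points, properly immersed with boundary $M$, and $-\nu$ points into it. So $M\in\mathcal M_k(H)$.

### Continuity

The forms $\beta$ and $\hat\omega$ are smooth up to the mirror curves and depend continuously on the immersion. The developing map is obtained by integrating them. Hence $\Phi$ is continuous.

Conversely, let $D_i\to D$. By (F2), for large $i$ the metric $D_i$ is obtained from $D$ by moving the vertices slightly. This is done by composing the developing map, near each vertex, with a diffeomorphism of $\mathbb S^2$ that is supported in a small cap and tends smoothly to the identity. The resulting metrics converge smoothly and are $(1+o(1))$-bi-Lipschitz to $g_D$. Lemma 8 shows that $\Phi^{-1}$ is continuous.

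With (F3), this proves Theorem A. ∎

Corollary B follows from (F2). For $k=3$, the three distances determine a triple up to $O(3)$. This gives two $SO(3)$-classes unless the triple lies on a great circle, which is the case of equality. ∎

## 6. Proof of Theorem C

Following [GKKRS], we compare an index formula with an upper bound obtained by linearising $\Phi$. We keep $s$ in the units of curvature $-1$, and take the asymptotic axes in $P$.

Let $\mathcal J$ and $\mathcal J_0$ be the spaces of Jacobi fields that are $O(e^{(1+\delta)s})$ and $O(e^{-(1+\delta)s})$ respectively. Superscripts $+$ and $-$ denote their even and odd parts under the reflection.

### The index formula

On an unduloid, separate variables in the rotation angle $\vartheta$, measured from $P$.

- In mode $0$, both solutions have exponential growth rate $0$. Indeed, axial translation gives a periodic solution, and on the cylinder the solutions are trigonometric.
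- In each of the modes $\cos\vartheta$ and $\sin\vartheta$, the rates are $\pm1$. The solutions come from parabolic Killing fields fixing an endpoint of the axis.
- In higher modes the rates have absolute value greater than $1$. This follows by Sturm comparison, since $\langle\nu,Z\rangle$ from Lemma 9 gives a positive solution of the mode-$1$ equation.

We use the Fredholm theory for asymptotically periodic ends [MPU, KMP]. Since $L$ is self-adjoint, its relative index formula says that $\dim\mathcal J^\pm-\dim\mathcal J_0^\pm$ is half the number of rates in $[-1,1]$ of the given parity, summed over the ends. Thus
$$\dim\mathcal J^+=2k+\dim\mathcal J_0^+,\qquad\dim\mathcal J^-=k+\dim\mathcal J_0^-.\tag{13}$$

The asymptotic expansion in the same theory gives the following. On each end, any $u\in\mathcal J^+$ equals the normal part of a Killing field preserving $P$, plus a field that is $O(e^{\mu s})$ for every $\mu>0$. Indeed, the Killing field removes the term of rate $1$, and there are no rates in $(0,1)$.

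### Odd fields

Let $u\in\mathcal J_0^-$. The function $n$ is odd and $|n|\ge H|z|$. So $v=u/n$ is smooth on $M$ and decays exponentially with its gradient. Integration by parts and (3) give
$$\int_Mn^2|\nabla v|^2=\int_Mv^2\,nLn\le0.$$
Hence $v=0$, and $\mathcal J_0^-=0$.

### Even fields

By (13), it remains to prove that $\dim\mathcal J^+\le2k$.

*Step 1: linearising the vertices.* For $u\in\mathcal J^+$ consider $f_\sigma=\exp(\sigma u\nu)$ on compact sets. Dots now denote $\partial_\sigma$ at $\sigma=0$. Define $\beta$ and $\hat\omega$ for $f_\sigma$ using a left-invariant coframe on $P$, viewed as the affine group. These forms are smooth up to the mirror curves, and $\beta$ restricts to zero on those curves.

The mean curvature of $f_\sigma$ is $H+O(\sigma^2)$. So the proof of Proposition 2 shows that (II) and (E) hold to first order in $\sigma$.

System (II) is the Maurer–Cartan equation of $SO(3)$. Integrating its linearisation over the disc gives a variation $\dot\phi$ of the developing map. It is unique up to an infinitesimal rotation and is constant on each $\Gamma_j$. We obtain a linear map
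$$\mathcal J^+\longrightarrow\Big(\bigoplus_jT_{v_j}\mathbb S^2\Big)\Big/\mathfrak{so}(3),$$
whose target has dimension $2k-3$. It suffices to show that its kernel comes from the three-dimensional space of Killing fields of $P$.

Let $u$ be in the kernel, and normalise so that $\dot\phi=0$ on all $\Gamma_j$. The variation $(\dot\phi,\dot h)$ of the spacelike surface has normal component
$$\rho=F\gamma\,m,\qquad m=\dot\tau-\langle d\phi(\nabla\tau),\dot\phi\rangle .$$
It solves (5). Since $g_S$ is conformal to $g_M$, the function $|\rho|$ is subharmonic on $M^+$.

*Step 2: boundary values.* The $g_D$-gradient $\nabla\tau$ is $\lambda_1^{-2}$ times the $g_M$-gradient. So $m$ is smooth up to $\Gamma_j$, where $\nabla\tau$ is the unit conormal $e$.

On $\Gamma_j$ we have $\dot\tau=0$, $\dot\phi=0$ and $\lambda_2=0$. Thus $m=0$ there, and by (6),
$$2\,e(m)=\partial_\sigma\big(d\tau(e)^2-|d\phi(e)|^2\big)=-\partial_\sigma\big(\lambda_2^2|e|_M^2\big)=0 .$$
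So $m=O(h^2)$. Since $\gamma\le K/h$ by (10), we get $\rho=O(h)$. The constants are controlled by local $C^2$ norms of $\dot\tau$ and $\dot\phi$.

*Step 3: growth.* The normal part of a Killing field preserving $P$ only reparametrises the spacelike surface. With the corresponding constant of integration, it has $\rho=0$, and $\dot\phi=0$ on the mirror curves.

Subtracting such a field on a given end, we may assume that $u=O(e^{\mu s})$ there for all $\mu>0$, without changing $\rho$. By Schauder estimates and integration, $\dot\tau$, $\dot\phi$ and their derivatives obey the same bounds. By Step 2, so does $\rho$.

*Step 4: conclusion.* The ends of $M$ are bi-Lipschitz to half-cylinders. So $M^+$ is conformally the unit disc, the ends correspond to boundary points $w_j$, and $e^s$ is bounded by a power of $|w-w_j|^{-1}$.

Thus $|\rho|$ is subharmonic, vanishes on the rest of the circle, and is $O(|w-w_j|^{-1/2})$ near each $w_j$. The Phragmén–Lindelöf principle gives $\rho\equiv0$.

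The variation of the spacelike surface is therefore tangential. After an infinitesimal reparametrisation of $M^+$, both $g_D$ and $h$ are unchanged to first order. So is the metric $|\eta/C|^2$ pulled back from $P$. Hence the projection to $P$ varies by a Killing field, and $u$ is the normal part of that field.

This proves $\dim\mathcal J^+\le(2k-3)+3=2k$. By (13), $\mathcal J_0=0$ and $\dim\mathcal J=3k$. ∎
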